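\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^3}
\newcommand{\K}{\mathcal{K}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\skw}{skew}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Non-uniqueness and the Osgood threshold]{Continuous entropy solutions of polyconvex adiabatic thermoelasticity: non-uniqueness and the Osgood threshold}
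\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Polyconvex; Thermoelasticity; Non-uniqueness; Measure-valued solutions; Relative entropy; Convex integration}
\subjclass[2020]{35Q74 (primary), 35A02, 35L65, 74B20, 74H25 (secondary)}

\begin{abstract}
We show that in three-dimensional adiabatic thermoelasticity the conservation laws and the Clausius--Duhem inequality do not determine the motion, even among continuous solutions of arbitrarily small strain. This holds for isotropic, frame-indifferent materials whose third-order elastic constants avoid an explicit exceptional set. For polyconvex materials we also find the exact range of weak versus strong uniqueness: it holds for all strong solutions with modulus of continuity $\omega$ if and only if $\int_0^1dr/\omega(r)=\infty$.
\end{abstract}

\maketitle

\section{Introduction}

The relative entropy method of Dafermos \cite{Daf} and DiPerna \cite{DiP} shows that a Lipschitz solution of a system of conservation laws with a convex entropy is the only admissible solution with its initial data, even among measure-valued solutions \cite{BDS}. For polyconvex materials this was proved in \cite{DST12} in the isothermal case, and by Christoforou, Galanopoulou and Tzavaras \cite{CGT} for adiabatic thermoelasticity. Quasiconvex energies are treated in \cite{GKV}, and a recent construction of measure-valued solutions is given in \cite{KTV}. Two questions remain. Do the laws of thermodynamics determine the motion when no Lipschitz solution is available? And how much of the Lipschitz regularity is really needed?

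In this article we answer both, for the system
\begin{equation}\label{sys}
\begin{aligned}
\del_tF&=\nabla v,\\
\del_tv&=\dv\Sigma,\\
\del_t\Big(\frac12|v|^2+e\Big)&=\dv(\Sigma^Tv),
\end{aligned}
\end{equation}
supplemented with the Clausius--Duhem inequality
\begin{equation}\label{CD}
\del_t\eta\ge0 .
\end{equation}
Here $F=\nabla y$ and $v=\del_ty$ are the deformation gradient and the velocity of a motion $y$, and $\eta$ is the entropy. The internal energy $e(F,\eta)$ determines the stress $\Sigma=\del_Fe$ and the temperature $\theta=\del_\eta e>0$. There is no heat supply.

The main result is a dichotomy governed by the Osgood condition
\begin{equation}\label{osg}
\int_0^1\frac{dr}{\omega(r)}=\infty
\end{equation}
on a concave modulus of continuity $\omega$. Under the constitutive hypotheses of Section \ref{sec2}, we prove the following.
\begin{enumerate}[label=(\alph*)]
\item If \eqref{osg} holds, every strong solution with modulus $\omega$ is unique in the class of dissipative measure-valued solutions (Theorem \ref{thm:uniq}).
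\item If \eqref{osg} fails, there is a travelling shear wave with modulus $\omega$, of arbitrarily small amplitude, whose initial data are shared by infinitely many global solutions of \eqref{sys}--\eqref{CD} with $(F,v,\eta)$ \emph{continuous} (Theorem \ref{thm:non}).
\end{enumerate}
Thus log-Lipschitz solutions are unique, while a solution lying in every H\"older space $C^\alpha$, $\alpha<1$, need not be. Part (a) uses polyconvexity and a growth condition. Part (b) uses isotropy and a condition on the third-order elastic constants which excludes only a hyperplane and a line (Appendix \ref{app}).

The solutions in (b) contain no shocks, so no criterion that restricts only shocks can discard them. Infinitely many of them conserve the entropy, and hence also solve the equations of isentropic elastodynamics with local conservation of energy. Infinitely many others come to rest in finite time. The set of entropy solutions with these data is not compact in $L^1_{\rm loc}$: its weak closure contains a measure-valued solution which is not a Dirac mass. Finally, data with infinitely many continuous entropy solutions are dense, in the uniform norm, near the state of rest (Corollary \ref{cor:dense}).

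For gas dynamics in several dimensions, non-uniqueness of entropy solutions goes back to De Lellis and Sz\'ekelyhidi \cite{DS}; see \cite{CDK} for Riemann data and \cite{GK} for continuous solutions. Those constructions use vorticity waves, which an elastic solid does not have. In elastodynamics, cavitation gives non-uniqueness with unbounded strain \cite{PS}. The closest work to (b) is that of Mao and Qu \cite{MQ1,MQ2}. In \cite{MQ2} they use elastic waves, added one direction at a time, to construct non-zero $C^1$ motions from zero data for a class of two-dimensional materials satisfying a null condition. These motions do not obey the energy inequality. In one dimension, Chen, Vasseur and Yu \cite{CVY} obtained non-unique continuous solutions of certain $2\times2$ systems, without an entropy inequality. Krupa \cite{Kru} obtained non-unique bounded entropy solutions of the $p$-system for a specially constructed pressure law and Riemann data. We know of no earlier non-uniqueness result for continuous entropy solutions of a frame-indifferent, strongly elliptic material.

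Regarding (a), Ghoshal, Jana and Koumatos \cite{GJK}, following \cite{FGJ}, relaxed the Lipschitz assumption to Besov regularity of order $\alpha>1/2$ together with a one-sided bound on the gradient. By (b), the one-sided bound cannot be dropped for any $\alpha<1$. Like them, we use the commutator estimate of \cite{CET}. Osgood's condition is classical in the uniqueness theory of ideal fluids \cite{Yud}, and its sharpness for linear transport was shown in \cite{CK,LLT}.

The proof of (b) is a convex integration in the spirit of Nash \cite{Nash}. As in \cite{Ise,Mar}, the energy balance is part of the construction. A packet of small elastic waves carries an energy, an energy flux and a mean stress, all quadratic in its amplitude, and for generic materials these triples fill a cone with non-empty interior. Two obstacles have to be overcome. Frame indifference imposes a nonlinear constraint on the stress, which must be kept exactly. Also, a longitudinal wave resonates with its own second harmonic, and in the absence of a null condition this leaves an error as large as the gain. We arrange that successive errors of this kind are nearly orthogonal, so that $M$ of them accumulate only like $\sqrt M$. The iteration starts from a subsolution, as in \cite{Sz}. Ours dismantles a lacunary version of Carroll's circularly polarized wave \cite{Car}, from the finest scale to the coarsest. This takes finite time when \eqref{osg} fails.

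The paper is arranged as follows. Section \ref{sec2} contains the hypotheses and the notions of solution, and Section \ref{sec3} proves (a). In Section \ref{sec4} we introduce subsolutions and compute the effect of adding waves. In Section \ref{sec5} we turn subsolutions into continuous entropy solutions, and in Section \ref{sec6} we prove (b). Appendix \ref{app} gives examples.

\section{Solutions of polyconvex adiabatic thermoelasticity}\label{sec2}

We work on $\T=(\R/2\pi\mathbb Z)^3$. A motion is a map $y$ for which $F=\nabla y$ and $v=\del_ty$ are periodic. We write $U=(F,v,\eta)$ and $\skw M=\frac12(M-M^T)$. Let $\Phi(F)=(F,\cof F,\det F)\in\R^{19}$ and $\Phi_{i\alpha}=\del\Phi/\del F_{i\alpha}$. Each $\Phi_{i\alpha}(F)$ is an affine function of $(F,\cof F)$, and
\begin{equation}\label{null}
\del_\alpha\Phi_{i\alpha}(\nabla y)=0 ,
\end{equation}
with summation over repeated tensor indices. For uniqueness we use two hypotheses.
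\begin{enumerate}[label=(H\arabic*)]
\item $e(F,\eta)=\hat e(\Phi(F),\eta)$, where $\hat e(\xi,\eta)$ is $C^3$ on an open convex set $\mathcal O\subset\R^{19}\times\R$, with $D^2\hat e>0$ and $\hat e_\eta>0$.
\item $|F|^4+|\Sigma(F,\eta)|\le C(1+|e(F,\eta)|)$.
\end{enumerate}
The convexity in (H1) is the Legendre transform of the conditions $\hat\psi_{\xi\xi}>0$, $\hat\psi_{\theta\theta}<0$ placed on the free energy in \cite{CGT}.

For non-uniqueness only the behavior near the reference state $(I,0)$ matters. This state need not be stress free. Let $\mathbb A=\del_F\Sigma$, and for a unit vector $n$ let $A(F,\eta,n)a=\mathbb A[a\otimes n]n$ be the acoustic tensor.
\begin{enumerate}[label=(H\arabic*),start=3]
\item $e$ is $C^\infty$ near $(I,0)$, and $e(Q_1FQ_2,\eta)=e(F,\eta)$ for all $Q_1,Q_2\in SO(3)$. The eigenvalues $c_1^2$, $c_2^2$ of $A(I,0,n)$ on $\mathcal E_1(n)=\R n$ and $\mathcal E_2(n)=n^\perp$ satisfy $c_1>c_2>0$.
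\end{enumerate}
In particular $\Sigma F^T$ is symmetric. Note that $\dim\mathcal E_m(n)=m$. Put
\[
B_n(a)=\tfrac12\,\del_F^2\Sigma(I,0)[a\otimes n,a\otimes n].
\]

\begin{lemma}\label{lem:iso}
Assume {\rm(H3)} and let $m\in\{1,2\}$. There are constants $g_m,\alpha_m,\beta_m$ such that, for every unit vector $n$, every $a\in\mathcal E_m(n)$ and every orthonormal basis $(a_i)$ of $\mathcal E_m(n)$,
\begin{gather}
\big(\mathbb A(I,0)[a\otimes n]\big)^Ta=c_m^2|a|^2n,\qquad B_n(a)n=g_m|a|^2n,\label{iso1}\\
R_m(n):=\frac1{mc_m^2}\sum_{i=1}^mB_n(a_i)=\alpha_mI+\beta_m\,n\otimes n .\label{iso2}
\end{gather}
\end{lemma}

\begin{proof}
We have $e(QFQ^T,\eta)=e(F,\eta)$ for $Q\in O(3)$, so all the expressions are equivariant under $O(3)$. The two vectors in \eqref{iso1} are even in $a$. They are therefore fixed by the rotation through $\pi$ about $n$, and so are parallel to $n$. The $n$-component of the first is $a\cdot A(I,0,n)a$. That of the second is a quadratic form on $\mathcal E_m(n)$ invariant under rotations about $n$. The sum in \eqref{iso2} does not depend on the basis, so it commutes with all orthogonal maps fixing $n$.
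\end{proof}

Our last hypothesis is the nondegeneracy condition
\begin{equation}\label{N}\tag{N}
3\alpha_1+\beta_1\ne3\alpha_2+\beta_2,\qquad(\beta_1,\beta_2)\ne(0,0).
\end{equation}
Since $R_m(n)$ is the derivative in $F$ of the logarithm of the mean wave speed, \eqref{N} has a simple meaning. Compression changes the ratio of the two sound speeds, and a shear strain makes at least one of them depend on the direction.

A \emph{modulus} is a continuous, increasing, concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$.

\begin{definition}
An \emph{entropy solution} is a pair $(y,\eta)$, with $U$ locally taking values in a compact set of states, which satisfies \eqref{sys}--\eqref{CD} and the initial conditions in the sense of distributions. It is called \emph{continuous} if $U$ is continuous up to $t=0$. A \emph{strong solution with modulus $\omega$} is a continuous entropy solution $\bar U$ on $[0,T]\times\T$ with $\del_t\bar\eta=0$ and
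\[
|\bar U(t,x)-\bar U(t,x')|\le C\omega(|x-x'|).
\]
\end{definition}

\begin{definition}\label{def:mv}
A \emph{dissipative measure-valued solution} with data $U^0$ consists of a motion $y$ and a Young measure $\nu=\nu_{(t,x)}$ in the state variable $\lambda_U=(\lambda_F,\lambda_v,\lambda_\eta)$ such that
\begin{gather*}
\big\la\nu,|\lambda_F|^4+|\lambda_v|^2+|\lambda_\eta|+|e|\big\ra\in L^\infty(L^1),\\
\la\nu,\Phi(\lambda_F)\ra=\Phi(F),\qquad\la\nu,\lambda_v\ra=v,
\end{gather*}
the relations
\begin{equation}\label{mv}
\del_t\Phi(F)=\del_\alpha\big(\Phi_{i\alpha}(F)v_i\big),\qquad
\del_tv=\dv\la\nu,\Sigma\ra,\qquad\del_t\la\nu,\lambda_\eta\ra\ge0
\end{equation}
hold in distributions with data $U^0$, and for a.e.\ $t$
\[
\mathcal D(t):=\int\Big(\frac12|v^0|^2+e(F^0,\eta^0)\Big)dx-\int\Big\la\nu,\frac12|\lambda_v|^2+e\Big\ra dx\ge0 .
\]
\end{definition}

This is the notion of \cite{CGT}, without heat supply or initial concentration, written in the variable $\eta$. The concentration measure enters only through its mass $\mathcal D$. The first relation in \eqref{mv} holds for all Lipschitz motions, and both it and the minors are stable under weak-$*$ convergence of such motions \cite{DST01}, \cite[Lemma 2.1]{CGT}. In particular every entropy solution is a dissipative measure-valued solution.

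\section{Uniqueness under the Osgood condition}\label{sec3}

In this section we assume (H1) and (H2). Write $z=(\Phi(F),\eta)$ and, for two states $U$ and $\tilde U$,
\begin{gather*}
I(U|\tilde U)=\tfrac12|v-\tilde v|^2+\hat e(z|\tilde z),\qquad
\hat e(z|\tilde z)=\hat e(z)-\hat e(\tilde z)-D\hat e(\tilde z)(z-\tilde z),\\
Z_{i\alpha}(U|\tilde U)=\big(\hat e_\xi(z)-\hat e_\xi(\tilde z)\big)\cdot\Phi_{i\alpha}(F)-\big(D\hat e_\xi(\tilde z)(z-\tilde z)\big)\cdot\Phi_{i\alpha}(\tilde F).
\end{gather*}

\begin{lemma}\label{lem:I}
Let $\tilde U$, $\tilde U_1$ range over a compact set of states, with $|\tilde U-\tilde U_1|$ sufficiently small. Then for all states $U$,
\begin{gather}
|F-\tilde F|^2+|\cof F-\cof\tilde F|^2+|Z(U|\tilde U)|\le CI(U|\tilde U),\label{I1}\\
I(U|\tilde U_1)\le C\big(I(U|\tilde U)+|\tilde U-\tilde U_1|^2\big).\label{I2}
\end{gather}
\end{lemma}

\begin{proof}
For a small $r_0>0$, the quantity $\hat e(z|\tilde z)$ is comparable to $|z-\tilde z|^2$ when $|z-\tilde z|\le2r_0$. For $|z-\tilde z|\ge r_0$, convexity along the segment gives $\hat e(z|\tilde z)\ge c(1+|z|)$. As $|\hat e(z)-\hat e(z|\tilde z)|\le C(1+|z|)$, it follows that $\hat e(z|\tilde z)$ is comparable to $1+|z|+|e|$ in this region.

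If $|z-\tilde z|\le r_0$, then \eqref{I1} follows from Taylor's formula, because $Z$ vanishes to second order at $\tilde z$. Otherwise it follows from $|Z|\le|\Sigma|+C(1+|z|)$ and (H2). The same two cases give \eqref{I2} when $|\tilde z-\tilde z_1|\le r_0$.
\end{proof}

Fix a strong solution $\bar U$ with modulus $\omega$ and a dissipative measure-valued solution with data $\bar U(0)$. Let $\tilde U=\bar U*\varrho_\ell$ be a standard mollification in $x$ at scale $\ell$, and set
\[
H_\ell(t)=\mathcal D(t)+\int\la\nu,I(\lambda_U|\tilde U)\ra\,dx,\qquad H_\ell(0)=\int I(\bar U|\tilde U)(0,x)\,dx .
\]

\begin{lemma}\label{lem:rel}
For small $\ell$ and all $0\le s<t$ outside a null set not containing $0$,
\[
H_\ell(t)\le H_\ell(s)+C\,\frac{\omega(\ell)}{\ell}\int_s^t\big(H_\ell+\omega(\ell)^2\big)\,dt',
\]
with $C$ independent of $\ell$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We have $|\tilde U-\bar U|\le C\omega(\ell)$ and $|\nabla\tilde U|\le C\omega(\ell)/\ell$. Moreover $\tilde U$ is $C^1$, $\tilde F$ is a gradient, and
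\[
\del_t\tilde F=\nabla\tilde v,\qquad\del_t\tilde\eta=0,\qquad\del_t\tilde v=\dv\big(\Sigma(\tilde U)+\Xi\big),\qquad\Xi=\Sigma(\bar U)*\varrho_\ell-\Sigma(\tilde U).
\]
Since $\nabla\varrho_\ell$ has zero mean,
\[
\nabla\Xi(x)=\int\nabla\varrho_\ell(x-x')\Big[\Sigma(\bar U(x'))-\Sigma(\tilde U(x))-D\Sigma(\tilde U(x))\big(\bar U(x')-\tilde U(x)\big)\Big]dx' ,
\]
and so $|\nabla\Xi|\le C\omega(\ell)^2/\ell$.

\textbf{Step 2.} Let $G=\hat e_\xi(\tilde z)$ and $\tilde\theta=\hat e_\eta(\tilde z)>0$. Up to an additive constant,
\[
H_\ell=\int\Big(\tfrac12|\tilde v|^2-\tilde v\cdot v-\hat e(\tilde z)-D\hat e(\tilde z)\la\nu,z-\tilde z\ra\Big)dx ,
\]
where $z=(\Phi(\lambda_F),\lambda_\eta)$. Testing \eqref{mv} with $G$, $\tilde v$ and $\tilde\theta$ gives, in distributions on $[0,T)$ with initial value $H_\ell(0)$,
\[
\frac{dH_\ell}{dt}\le\int\Big(\nabla\tilde v:\la\nu,\Sigma\ra-\del_t\tilde v\cdot(v-\tilde v)+\del_\alpha G\cdot\Phi_{i\alpha}(F)v_i-D^2\hat e(\tilde z)\big[\del_t\tilde z,\la\nu,z-\tilde z\ra\big]\Big)dx .
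\]
Here $\del_t\tilde z=(\Phi_{i\alpha}(\tilde F)\del_\alpha\tilde v_i,0)$. By \eqref{null},
\[
\del_t\tilde v_i=\del_\alpha G\cdot\Phi_{i\alpha}(\tilde F)+(\dv\Xi)_i,\qquad
\int\del_\alpha G\cdot\Phi_{i\alpha}(F)\tilde v_i\,dx=-\int G\cdot\Phi_{i\alpha}(F)\del_\alpha\tilde v_i\,dx .
\]
Since $\Phi_{i\alpha}(F)=\la\nu,\Phi_{i\alpha}(\lambda_F)\ra$, we obtain
\[
\frac{dH_\ell}{dt}\le\int\Big(\nabla\tilde v:\la\nu,Z\ra+\del_\alpha G\cdot\big(\Phi_{i\alpha}(F)-\Phi_{i\alpha}(\tilde F)\big)(v_i-\tilde v_i)-\dv\Xi\cdot(v-\tilde v)\Big)dx .
\]
The claim follows from Step 1, \eqref{I1}, the inequalities of Jensen and Young, and $\mathcal D\ge0$.
\end{proof}

\begin{theorem}\label{thm:uniq}
Assume {\rm(H1)}, {\rm(H2)} and \eqref{osg}. Let $\bar U$ be a strong solution with modulus $\omega$ on $[0,T]\times\T$. Then every dissipative measure-valued solution with data $\bar U(0)$ satisfies $\nu=\delta_{\bar U}$ and $\mathcal D=0$ almost everywhere.
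\end{theorem}

\begin{proof}
Let $H=\mathcal D+\int\la\nu,I(\lambda_U|\bar U)\ra dx$, with $H(0)=0$. By Lemma \ref{lem:rel}, Gronwall's inequality and \eqref{I2}, there is $C_1\ge1$ such that
\[
H(t)\le C_1\big(H(s)+\omega(\ell)^2\big)\exp\big(C_1(t-s)\,\omega(\ell)/\ell\big).
\]
Let $\Lambda=6C_1$. For large $j$ define $\ell_j$ by $\omega(\ell_j)^2=\Lambda^{-j}$, and put $h_j=\ell_j/(C_1\omega(\ell_j))$. Outside one null set of times, $H(s)\le\Lambda^{-j}$ implies $H(t)\le\Lambda^{1-j}$ for $s\le t\le s+h_j$. We apply this for $j=N,N-1,\dots,k+1$, starting from $s=0$ and advancing by at least $h_j/2$ each time. This gives $H\le\Lambda^{-k}$ for a.e.\ $t\le\min\{T,\frac12\sum_{j=k+1}^Nh_j\}$. Now
\[
\int_{\ell_{j+1}}^{\ell_j}\frac{dr}{\omega(r)}\le\frac{\ell_j}{\omega(\ell_{j+1})}=C_1\Lambda^{1/2}h_j ,
\]
so $\sum h_j=\infty$ by \eqref{osg}. Letting $N\to\infty$ and then $k\to\infty$ yields $H=0$ a.e.
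\end{proof}

\begin{remark}\rm
Hypothesis (H2) was used only on the support of $\nu$. It is not needed for uniqueness among entropy solutions.
\end{remark}

\section{Subsolutions and waves of small amplitude}\label{sec4}

From now on we assume (H3) and \eqref{N}, and $\II$ denotes an open interval of times.

\begin{definition}
A \emph{subsolution} on $\II\times\T$ is a smooth collection $(y,\eta,S,E,J)$ with
\begin{equation}\label{sub}
\del_t^2y=\dv S,\qquad\del_tE+\dv J=0,\qquad\del_t\eta\ge0,\qquad\skw(SF^T)=0 .
\end{equation}
Its \emph{defect} is $D=(d,q,\tau)\in\R\times\R^3\times\mathrm{Sym}(3)$, where
\[
d=E-\tfrac12|v|^2-e(F,\eta),\qquad q=J+S^Tv,\qquad\tau=\big(S-\Sigma(F,\eta)\big)F^T .
\]
\end{definition}

If $D=0$, then \eqref{sub} is \eqref{sys}--\eqref{CD}. In terms of the defect, the two conservation laws in \eqref{sub} read
\begin{equation}\label{subD}
\del_tv=\dv(\Sigma+\tau F^{-T}),\qquad\del_td+\dv q=\tau F^{-T}:\nabla v-\theta\,\del_t\eta .
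\end{equation}
We shall see that waves of family $m$ in the direction $n$ remove from the defect a multiple of
\[
\Gamma_m(n)=\big(1,\ c_mn,\ R_m(n)\big).
\]
Let $\K_1$ be the convex hull of all the $\Gamma_m(n)$, which is compact, and let $\K$ be the cone over $\K_1$.

\begin{lemma}\label{lem:cone}
The interior of $\K$ contains points $\Gamma_0=(1,0,\alpha_0I)$ and $\Gamma_*=(1,c_2e_1,R_*)$, with $R_*e_1$ parallel to $e_1$.
\end{lemma}

\begin{proof}
The differences $\Gamma_m(n)-\Gamma_m(-n)$ span the $q$-components. Since some $\beta_m\ne0$, the differences $R_m(n)-R_m(n')$ span the traceless symmetric matrices. Modulo these two spaces, the $\Gamma_m(n)$ reduce to the vectors $(1,3\alpha_m+\beta_m)$, which are independent by \eqref{N}. Hence $\K$ has interior points. Its interior is convex and invariant under $(d,q,\tau)\mapsto(d,Qq,Q\tau Q^T)$, so averaging over $O(3)$ gives $\Gamma_0$. Take $\Gamma_*=(1-c_2/c_1)\Gamma_0+(c_2/c_1)\Gamma_1(e_1)$.
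\end{proof}

The next lemma restores the symmetry in \eqref{sub}. It is a Lagrangian form of Belinfante's symmetrization of the stress \cite{Bel}.

\begin{lemma}\label{lem:torque}
Let $F=\nabla y$ be smooth on $\T$ with $|F-I|\le\frac12$. There is a linear map $\mathcal T_F$, from smooth skew matrix fields to smooth matrix fields, such that
\begin{gather*}
\dv\mathcal T_F\Omega=0,\qquad\skw\big((\mathcal T_F\Omega)F^T\big)=\Omega,\\
\|\mathcal T_F\Omega\|_\infty\le C\big(\|\nabla\Omega\|_\infty+(1+\|\nabla F\|_\infty)\|\Omega\|_\infty\big).
\end{gather*}
It preserves smooth dependence on the parameter $t$.
\end{lemma}

\begin{proof}
Let $\Omega_{\rm av}$, $F_{\rm av}$ be the averages over $\T$, and $T_0=\Omega_{\rm av}F_{\rm av}^{-T}$. Then $\Omega'=\Omega-\skw(T_0F^T)$ has zero average. Averaging and integrating in $x_3$, $x_2$, $x_1$ in turn, we write $\Omega'=\del_\beta M^\beta$, with $M^\beta$ skew and periodic, $\|M\|_{C^0}\le C\|\Omega'\|_{C^0}$ and $\|M\|_{C^1}\le C\|\Omega'\|_{C^1}$. Put
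\[
m_{ijl}=M^\beta_{ij}F_{l\beta},\qquad k_{ijl}=m_{ijl}-m_{ilj}-m_{jli},\qquad K_{i\alpha\beta}=k_{ijl}F^{-1}_{\alpha j}F^{-1}_{\beta l}.
\]
Then $k_{ijl}=-k_{ilj}$ and $k_{ijl}-k_{jil}=2m_{ijl}$. Thus $K$ is antisymmetric in $\alpha,\beta$, and $(T_1)_{i\alpha}=\del_\beta K_{i\alpha\beta}$ is divergence free. As $F$ is a gradient, $(T_1F^T)_{ij}=\del_\beta(K_{i\alpha\beta}F_{j\alpha})$, whose skew part is $\del_\beta M^\beta_{ij}$. Set $\mathcal T_F\Omega=T_0+T_1$.
\end{proof}

Given $\eps>0$ and a smooth positive function $\delta$ on $\II\times\T$, we call a subsolution \emph{$(\eps,\delta)$-small} if
\[
|F-I|+|\eta|\le\eps,\qquad|D|\le\delta\le\eps^2 .
\]
Let $b\in C_c^\infty(\II\times\T)$ and let $K_b$ be the projection of $\supp b$ on $\II$. A \emph{modification} is a subsolution, marked by $+$, which has the same $\eta$, coincides with the given one for $t\notin K_b$, and satisfies
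\begin{equation}\label{mod}
|F^+-F|+|v^+-v|\le C\delta^{1/2}.
\end{equation}
In the next two lemmas, $\sup|y^+-y|$ can in addition be made as small as we wish.

\begin{lemma}\label{lem:wave}
There are $\eps_0$ and $C$, depending only on the material, with the following property. Consider an $(\eps,\delta)$-small subsolution with $\eps\le\eps_0$, a family $m$ and a unit vector $n$. Let $N$ be a smooth symmetric matrix field with $Nn=n$, and let $b\in C_c^\infty$ satisfy $b^2(1+|N|)\le\delta$. Then there are a modification and a smooth function $\varphi$ with $|\varphi|\le Cb^2$ such that
\begin{equation}\label{wave}
\big|D^+-D+b^2\Gamma_m(n)+(0,0,\varphi N)\big|\le C\eps\delta .
\end{equation}
\end{lemma}

\begin{proof}
Terms written $O(\eps)$, $O(\eps\delta)$ and so on have constants depending only on the material. Terms written $O(\lambda^{-k})$ may depend on everything except the large frequency $\lambda$. Note that $\delta^{3/2}\le\eps\delta$.

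\textbf{Step 1.} We first define the waves. Take a fine grid of cubes $Q$ in space-time and smooth functions $\chi_Q$ with $\sum\chi_Q^2=1$, supported in slightly larger cubes. Give the cubes $16$ colors so that distinct $\chi_Q$ of one color have disjoint supports. For each $Q$ with $b\chi_Q\not\equiv0$, evaluate the symmetric matrix $A(F,\eta,n)$ at one point of $\supp(b\chi_Q)$. As $c_1\ne c_2$, it has $m$ orthonormal eigenvectors within $O(\eps)$ of an orthonormal basis of $\mathcal E_m(n)$, with eigenvalues $c_m^2+O(\eps)$.

Index the pairs (cube, eigenvector) by $j$, and denote the cut-off, the eigenvector and the eigenvalue by $\chi_j$, $a_j$ and $u_j^2$, with $u_j>0$. We take the grid so fine that
\begin{equation}\label{freeze}
|A(F,\eta,n)a_j-u_j^2a_j|\le\eps\delta^{1/2}\quad\text{on }\supp(b\chi_j).
\end{equation}
Choose $\kappa_j\in\{1,3,\dots,63\}$ so that distinct indices with overlapping supports have distinct $\kappa_j$. On $\supp\chi_j$ let $\vartheta_j=\kappa_j(n\cdot x-u_jt)$, and set
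\[
h_j=\Big(\frac2m\Big)^{1/2}\frac{b\chi_j}{c_m}\cos\lambda\vartheta_j,\qquad p=\sum_jh_ja_j .
\]
Let $p_0$ be the orthogonal projection of $p$ on $\mathcal E_m(n)$. Then $|p|\le C|b|$ and $p-p_0=O(\eps\delta^{1/2})$.

By an \emph{oscillating field} we mean a finite sum of terms $\mathrm{Re}(ge^{i\lambda\vartheta})$, where $g$ is smooth, independent of $\lambda$ and supported in $\supp b$, and $\vartheta$ is on $\supp g$ an integer combination of the $\vartheta_j$ with $\nabla\vartheta=\kappa n\ne0$. The \emph{speed} of such a term is $-\del_t\vartheta/\kappa$. A quadratic expression in the $h_j$ is the sum of a mean, denoted by a bar, and an oscillating field whose terms have speeds $c_m+O(\eps)$. We have $\overline{h_ih_j}=0$ for $i\ne j$ and $\overline{h_j^2}=b^2\chi_j^2/(mc_m^2)$. With \eqref{iso2} this gives
\begin{equation}\label{means}
c_m^2\overline{|p|^2}=b^2,\qquad\overline{B_n(p_0)}=b^2R_m(n)+O(\eps\delta).
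\end{equation}

\textbf{Step 2.} Next we define the principal part of the perturbation. Let
\begin{gather*}
F'=p\otimes n,\qquad v'=-\sum_ju_jh_ja_j,\qquad\varphi=g_m\big(|p_0|^2-\overline{|p_0|^2}\big),\\
S_1=\mathbb A(F,\eta)[F']+\sum_jh_j\big(u_j^2a_j-A(F,\eta,n)a_j\big)\otimes n,\\
S_2=B_n(p_0)-\overline{B_n(p_0)}-\varphi N .
\end{gather*}
These fields are oscillating, $S_1n=\sum u_j^2h_ja_j$, and $S_2n=0$ by \eqref{iso1}. Taylor's formula, \eqref{freeze} and \eqref{means} give
\begin{equation}\label{stress}
S+S_1+S_2-\Sigma(F+F',\eta)=\tau F^{-T}-b^2R_m(n)-\varphi N+O(\eps\delta).
\end{equation}
Consider
\[
\Omega_0=\skw\big((S+S_1+S_2)(F+F')^T\big)=\skw\big((S_1+S_2)F^T+Sn\otimes p+S_1n\otimes p\big).
\]
It is oscillating, because the mean of $S_1n\otimes p$ is symmetric. It is $O(\eps\delta)$ by \eqref{stress}, because $\Sigma F^T$, $\tau$, $R_m(n)$ and $N$ are symmetric. Let $\hat n=F^{-T}n/|F^{-T}n|$, and for skew $\Omega$ put
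\[
\mathcal L\Omega=(\Omega-\Omega\hat n\otimes\hat n-\hat n\otimes\Omega\hat n)F^{-T}.
\]
Then $(\mathcal L\Omega)n=0$ and $\skw((\mathcal L\Omega)(F+F')^T)=\Omega$. Therefore $S'=S_1+S_2-\mathcal L\Omega_0$ satisfies
\begin{equation}\label{Sprime}
S'n=\sum_ju_j^2h_ja_j,\qquad\skw\big((S+S')(F+F')^T\big)=0 .
\end{equation}
Let $E_2=c_m^2(|p|^2-\overline{|p|^2})$. Let $J_2$ be obtained from $E_2$ by multiplying each term by its speed and by $n$, so that $J_2=c_mE_2n+O(\eps\delta)$. Finally set
\[
E'=v\cdot v'+S:F'+E_2,\qquad J'=-S'^Tv-S^Tv'+J_2 .
\]
With $f_j=h_j(a_j\cdot Sn-u_j\,v\cdot a_j)$ we have
\begin{equation}\label{polar}
E'=\sum_jf_j+E_2,\qquad J'\cdot n=\sum_ju_jf_j+J_2\cdot n .
\end{equation}

\textbf{Step 3.} We compute the defect $(d',q',\tau')$ of the fields $F+F'$, $v+v'$, $S+S'$, $E+E'$, $J+J'$. By \eqref{stress},
\[
\tau'=\tau-b^2R_m(n)-\varphi N+O(\eps\delta).
\]
Up to errors $O(\eps\delta^{1/2})$, we have $v'=-c_mp_0$ and $S'=\mathbb A(I,0)[p_0\otimes n]$. Hence \eqref{iso1} and \eqref{means} give
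\begin{align*}
d'&=d+\tau F^{-T}:F'+E_2-\tfrac12|v'|^2-\tfrac12\mathbb A[F']:F'+O(\delta^{3/2})\\
&=d+E_2-c_m^2|p|^2+O(\eps\delta)=d-b^2+O(\eps\delta),\\
q'&=q+J_2+S'^Tv'=q+c_m\big(E_2-c_m^2|p|^2\big)n+O(\eps\delta)=q-c_mb^2n+O(\eps\delta).
\end{align*}
So these fields satisfy \eqref{mod} and \eqref{wave}. It remains to satisfy \eqref{sub} exactly, by corrections of size $O(\lambda^{-1})$ supported in $K_b\times\T$. As $\delta$ has a positive minimum on this set, such corrections are harmless for large $\lambda$.

\textbf{Step 4.} We restore the conservation laws. Write $\del_n=n\cdot\nabla$. For an oscillating field $X$, let $\Psi_X$ be obtained by replacing each $g$ by $g/(i\lambda\kappa)$. If $X$ is a vector field with $X\cdot n=0$, we may assume that $g\cdot n=0$ in each term. Then
\[
X^\natural=\del_n\Psi_X-n\dv\Psi_X
\]
is divergence free, and $X^\natural-X$ is $\lambda^{-1}$ times an oscillating field. For matrix fields with $Xn=0$ we apply this to each row.

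By \eqref{Sprime}, $S'=\sum u_j^2h_ja_j\otimes n+S^\perp$ with $S^\perp n=0$. With $w_j=-(\lambda\kappa_j)^{-2}h_j$, set
\[
y^+=y+\sum_ja_j\del_nw_j,\qquad S^\sharp=S+\sum_j\del_t^2w_j\,a_j\otimes n+(S^\perp)^\natural .
\]
Then $\del_t^2y^+=\dv S^\sharp$ and $y^+-y=O(\lambda^{-1})$. The fields $F^+$, $v^+$, $S^\sharp$ differ from $F+F'$, $v+v'$, $S+S'$ by oscillating fields multiplied by $\lambda^{-1}$ and $\lambda^{-2}$.

By \eqref{polar}, $(E',J')$ is a sum of pairs $(f,ufn)$, with $f$ a single term of speed $u$, and of one pair $(0,X)$ with $X\cdot n=0$. We replace these by $(\del_n\Psi_f,-n\,\del_t\Psi_f)$ and $(0,X^\natural)$, and add them to $(E,J)$. The result satisfies $\del_tE^++\dv J^+=0$ and differs from $(E+E',J+J')$ by $O(\lambda^{-1})$.

\textbf{Step 5.} We restore the symmetry. Let $O_2$ stand for a field which is $O(\lambda^{-2})$ and whose gradient is $O(\lambda^{-1})$. The phases in $F^+-F$ are the $\vartheta_l$, and those in $S^\sharp-S$ are of the form $\vartheta_i$ or $\vartheta_i\pm\vartheta_j$. Since the $\kappa_j$ are odd and locally distinct, each phase in a product of the two either vanishes identically or has non-zero gradient. So by \eqref{Sprime},
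\[
\skw\big(S^\sharp(F^+)^T\big)=\lambda^{-1}(\Omega_1+\Omega_2)+O_2 ,
\]
with $\Omega_1$ smooth and independent of $\lambda$, and $\Omega_2$ oscillating. Let $T_1=\mathcal T_F\Omega_1$, which does not depend on $\lambda$, and
\[
S^\flat=S^\sharp-\lambda^{-1}T_1-\lambda^{-1}\big[\mathcal L\big(\Omega_2-\skw(T_1n\otimes p)\big)\big]^\natural .
\]
Then $\dv S^\flat=\dv S^\sharp$ and $\Omega_3:=\skw(S^\flat(F^+)^T)=O_2$. As $\nabla F^+=O(\lambda)$, Lemma \ref{lem:torque} gives $\mathcal T_{F^+}\Omega_3=O(\lambda^{-1})$. The choice $S^+=S^\flat-\mathcal T_{F^+}\Omega_3$ completes the proof.
\end{proof}

The term $\varphi N$ in \eqref{wave} is the resonant error. It is as large as the gain, but only the normal part of $N$ is prescribed. We use this freedom to remove it.

\begin{lemma}\label{lem:stage}
For every $\sigma>0$ there are $\eps$ and $C$, depending only on $\sigma$ and the material, with the following property. Consider an $(\eps,\delta)$-small subsolution, a function $b\in C_c^\infty$ with $b^2\le\delta$, and a smooth field $G$ with values in $\K_1$. Then there is a modification with
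\[
|D^+-D+b^2G|\le\sigma\delta .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Suppose first that $G=\Gamma_m(n)$ is constant. Choose pairwise non-parallel unit vectors $n_1,n_2,n_3$ with $|\Gamma_m(n_i)-G|\le\sigma/3$. For a symmetric matrix $Z$, let $Z_i=(I-n_i\otimes n_i)Z(I-n_i\otimes n_i)$. A non-zero quadratic form on $\R^3$ cannot vanish on three distinct planes, so $|Z|^2\le C_\sigma\sum|Z_i|^2$. Define smooth functions $\gamma_i>0$ and $N_i$ of $Z$ by
\[
\gamma_i^2=\frac{1+|Z_i|^2}{\sum_l(1+|Z_l|^2)},\qquad N_i=n_i\otimes n_i-\frac{n_i\cdot Zn_i}{1+|Z_i|^2}\,Z_i .
\]
Then $\sum\gamma_i^2=1$, $N_in_i=n_i$ and $N_i:Z=(n_i\cdot Zn_i)/(1+|Z_i|^2)$. Consequently
\begin{equation}\label{balance}
\gamma_i^2\big(1+|N_i|+|N_i:Z|\big)\le C_\sigma\qquad\text{for all }Z .
\end{equation}

We perform $M$ rounds, starting from the field $Z^0=0$. In round $r$ we apply Lemma \ref{lem:wave} three times in succession, with direction $n_i$, amplitude $M^{-1/2}b\,\gamma_i(Z^r)$ and matrix $N_i(Z^r)$. The condition on the amplitude holds if $M\ge C_\sigma$. If $\varphi_i$ are the resulting functions, we set
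\[
Z^{r+1}=Z^r+X^r,\qquad X^r=\frac M\delta\sum_i\varphi_iN_i(Z^r).
\]
Since $|\varphi_i|\le C\gamma_i^2\delta/M$, \eqref{balance} gives $|X^r|+|X^r:Z^r|\le C_\sigma$. Hence $|Z^{r+1}|^2\le|Z^r|^2+C_\sigma$. The sum of all $3M$ resonant errors is $\delta Z^M/M$, so it is bounded by $C_\sigma\delta M^{-1/2}$. We fix $M$ so that this is at most $\sigma\delta/3$.

The main terms in \eqref{wave} add up to $b^2G$, with an error at most $\sigma\delta/3$. Lemma \ref{lem:wave} turns an $(\eps,\delta)$-small subsolution into a $(C\eps,C^2\delta)$-small one, and it is used $3M$ times. So for small $\eps$ all the applications are legitimate, and the right-hand sides of \eqref{wave} add up to at most $C_\sigma\eps\delta\le\sigma\delta/3$.

\textbf{Step 2.} In general, take finitely many points $G_l\in\K_1$ and smooth functions $\psi_l$, supported within $\sigma/2$ of $G_l$, with $\sum\psi_l^2=1$ on $\K_1$. Each $G_l$ is a finite convex combination of vectors $\Gamma_m(n)$. Thus $b^2G$ lies within $\sigma\delta/2$ of a sum $\sum_kb_k^2\Gamma_{m_k}(n_k)$. Here each $b_k$ is a constant multiple of some $b\,\psi_l(G)$, $b_k^2\le\delta$, and the finite list $(m_k,n_k)$ depends only on $\sigma$. We apply Step 1 to each term in turn. Each tolerance is chosen after the constants of the preceding applications, so that the errors sum to at most $\sigma\delta/2$, and $\eps$ is chosen last.
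\end{proof}

\section{From subsolutions to continuous entropy solutions}\label{sec5}

Let $0<\sigma\le\frac12$. We call a subsolution \emph{$\sigma$-admissible} if at every point $d>0$ and the closed ball of radius $\sigma d$ about $D$ lies in $\K$.

\begin{theorem}\label{thm:h}
Assume {\rm(H3)} and \eqref{N}. For every $\sigma\in(0,\frac12]$ there are $\eps$ and $C$ with the following property. Consider a $\sigma$-admissible subsolution on $\II\times\T$ with $|F-I|+|\eta|+d^{1/2}\le\eps$, and a positive continuous function $\zeta$ on $\II$. Then there is a $C^1$ motion $y^*$ such that $(y^*,\eta)$ solves \eqref{sys}--\eqref{CD} in $\II\times\T$ and
\begin{equation}\label{close}
|y^*-y|\le\zeta(t),\qquad|F^*-F|+|v^*-v|\le Cd^{1/2}.
\end{equation}
If $\II=(0,T)$, if $y$ and $U$ extend continuously to $t=0$, and if $d\to0$ uniformly as $t\to0$, then this yields infinitely many continuous entropy solutions with data $U(0)$.
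\end{theorem}

\begin{proof}
Let $\Lambda=1+\max_{\Gamma\in\K_1}|\Gamma|$. We use Lemma \ref{lem:stage} with tolerance $\sigma/(12\Lambda)$. Choose $\chi_k\in C_c^\infty(\II;[0,1])$, $k\ge0$, such that $\chi_{k+1}=1$ on $\supp\chi_k$ and the supports exhaust $\II$. Set $\rho_0=1$ and $\rho_{k+1}=\rho_k(1-\frac12\chi_k^2)$. We construct subsolutions with defects $D_k$, starting from the given one, such that
\begin{equation}\label{ind}
\Delta_k:=D_k-\rho_kD\quad\text{satisfies}\quad|\Delta_k|\le\tfrac12\sigma\rho_kd .
\end{equation}

Suppose \eqref{ind} holds. Then $D_k-\frac12\rho_kD=\frac12\rho_k(D+2\Delta_k/\rho_k)$ lies in $\K$, and its first component lies between $\frac14\rho_kd$ and $\rho_kd$. So $\chi_k^2(D_k-\frac12\rho_kD)=b^2G$, with $b\in C_c^\infty$ and $G$ a smooth field with values in $\K_1$. Lemma \ref{lem:stage} with $\delta=\Lambda\rho_kd$ gives the next subsolution. It agrees with the previous one for $t\notin\supp\chi_k$, and
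\begin{gather}
\Delta_{k+1}=(1-\chi_k^2)\Delta_k+\Theta_k,\qquad|\Theta_k|\le\tfrac1{12}\sigma\rho_kd,\label{rec}\\
|F_{k+1}-F_k|+|v_{k+1}-v_k|\le C(\rho_kd)^{1/2},\qquad|y_{k+1}-y_k|\le2^{-k-1}\zeta .\label{incr}
\end{gather}
Since $\Delta_k$ is supported where $\chi_k=1$, the term $(1-\chi_k^2)\Delta_k$ vanishes. As $\rho_k\le2\rho_{k+1}$, \eqref{ind} persists.

Fix $t$, and let $k_0$ be the first index with $t\in\supp\chi_{k_0}$. The increments \eqref{incr} vanish at time $t$ for $k<k_0$, and $\rho_k(t)\le2^{k_0+1-k}$ for $k\ge k_0$. So the increments of $(F,v)$ sum to at most $Cd^{1/2}$. For small $\eps$, this shows inductively that the smallness required by Lemma \ref{lem:stage} holds at every stage. It also shows that $y_k$ converges in $C^1_{\rm loc}$ to a motion $y^*$ satisfying \eqref{close}. Since $D_k\to0$ locally uniformly, \eqref{sub} becomes \eqref{sys}--\eqref{CD} in the limit.

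For the last assertion take $\zeta(t)\to0$ as $t\to0$. By \eqref{close}, the solution is continuous up to $t=0$ and has data $U(0)$. Its total energy equals the constant $\int E\,dx$, whereas that of $(y,\eta)$ is $\int(E-d)\,dx$. So $y^*\ne y$, and as $\zeta$ is arbitrary there are infinitely many such solutions.
\end{proof}

The following consequence is obtained by a device from \cite{DS}.

\begin{corollary}\label{cor:dense}
Assume {\rm(H3)} and \eqref{N}. There is $\eps_1>0$ with the following property. If $\bar U$ is a smooth solution on $(-T,T)\times\T$ with $|\bar F-I|+|\bar\eta|\le\eps_1$, then every uniform neighborhood of $\bar U(0)$ contains data with infinitely many continuous entropy solutions on $[0,T)\times\T$.
\end{corollary}

\begin{proof}
For a small constant $d_0>0$, equip $\bar U$ with the defect
\[
D=d_0\big(1+\alpha_0(\det\bar F-1),\ 0,\ \alpha_0(\det\bar F)I\big).
\]
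Then $\tau\bar F^{-T}=d_0\alpha_0\cof\bar F$, so \eqref{subD} holds. By Lemma \ref{lem:cone} this subsolution is $\sigma$-admissible for a fixed $\sigma$, if $\eps_1$ is small.

We repeat the iteration above with cut-offs such that $\chi_k(0)=1$, $\chi_k=1$ on $\supp\chi_{k+1}$, and the supports shrink to $\{0\}$. On $\supp\chi_k$ we now have $\rho_k=2^{-k}$ and, for $k\ge1$, $\Delta_k=\Theta_{k-1}$. So \eqref{rec} gives $|\Delta_{k+1}|\le\frac14\sigma\rho_kd$ there, and \eqref{ind} persists. The fields $U_k$ converge uniformly, to a limit within $Cd_0^{1/2}$ of $\bar U$. Near each $t>0$ only finitely many steps act. Hence the limit is a $(\sigma/4)$-admissible subsolution on $(0,T)\times\T$ whose defect tends to $0$ as $t\to0$. Theorem \ref{thm:h} applies to it if $\eps_1$ and $d_0$ are small.
\end{proof}

Smooth data near the reference state generate smooth solutions for a short time in both directions \cite{HKM}. So the data with infinitely many continuous entropy solutions, locally in time, are uniformly dense among continuous data with $|F-I|+|\eta|<\eps_1$.

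\section{Non-uniqueness when the Osgood condition fails}\label{sec6}

We identify $e_1^\perp$ with $\mathbb C$. For $F=I+P\otimes e_1$ with $P\in e_1^\perp$ small, invariance under the orthogonal maps fixing $e_1$ gives
\[
\Sigma(F,0)e_1=\varpi(|P|)e_1+\mu(|P|)P ,
\]
where $\varpi$ and $\mu$ are smooth and even, and $\mu(0)=c_2^2$. Fix a small $\gamma>0$ and let $c=\mu(\gamma)^{1/2}$. For any continuous profile $\bar P$ with $|\bar P|\equiv\gamma$, the fields
\begin{equation}\label{carroll}
\bar F=I+\bar P(x_1-ct)\otimes e_1,\qquad\bar v=-c\bar P(x_1-ct),\qquad\bar\eta=0
\end{equation}
solve \eqref{sys}. Indeed $\bar\Sigma e_1=\varpi(\gamma)e_1+c^2\bar P$, and both the energy density and $\bar v\cdot\bar\Sigma e_1$ are constant.

We shall deform $\bar P$ through profiles of constant length. All of them change sign under $s\mapsto s+\pi$, and $\del_s^{-1}$ denotes the antiderivative within this class.

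\begin{lemma}\label{lem:profile}
Suppose that \eqref{osg} fails, and let $\gamma>0$. There is a continuous function $P:[0,\infty)\times\R\to\mathbb C$, smooth for $t>0$, with $P(t,s+\pi)=-P(t,s)$, such that
\begin{enumerate}[label=(\roman*)]
\item $|P(t,s)|=r(t)$, where $r(0)=\gamma$, $r(t)<\gamma$ for $t>0$, and $r(t)=0$ for large $t$;
\item $|P(0,s)-P(0,s')|\le C\omega(|s-s'|)$;
\item $V=\del_s^{-1}\del_tP$ and $Y=\del_s^{-2}\del_t^2P$ satisfy $|V|+|Y|\le\gamma(\gamma^2-r^2)$ for $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $t$ by a small multiple of $t$, it suffices to obtain (iii) with some constant $C_\gamma$ in place of the factor $\gamma$.

\textbf{Step 1.} We choose the frequencies. The function $L(h)=\omega(h)/h$ is non-increasing, and $\int_0^\infty d\varrho/L(e^{-\varrho})<\infty$ since \eqref{osg} fails. For $k\ge1$ let $\varrho_k$ be the least $\varrho\ge0$ with $L(e^{-\varrho})\ge2^k$. Then
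\[
\sum_k2^{-k}\varrho_k=\int_0^\infty\sum_{k:\,\varrho<\varrho_k}2^{-k}\,d\varrho\le\int_0^\infty\frac{2\,d\varrho}{L(e^{-\varrho})}<\infty .
\]
Let $\lambda_0=100$, and let $\lambda_k$ be the least even integer not smaller than $e^{\varrho_k}$ and $\lambda_{k-1}^{3/2}$. From $\log\lambda_k\le\varrho_k+\frac32\log\lambda_{k-1}+1$ we deduce
\begin{equation}\label{sum}
\sum_k2^{-k}\log\lambda_k<\infty .
\end{equation}
Put $a_k=2^k/\lambda_k$. Then $a_{k+1}\le a_k/2$ and $\sum_{k\ge1}a_k\le1/100$. Define
\[
f_k(s)=\exp\Big(is+i\sum_{1\le l<k}a_l\cos\lambda_ls\Big),\qquad P(0,s)=\gamma\lim_{k\to\infty}f_k(s).
\]
If $h=|s-s'|$ and $1/\lambda_{k+1}<h\le1/\lambda_k$, the increment of the phase is at most
\[
h+\sum_{l\le k}2^lh+2\sum_{l>k}a_l\le C2^kh\le CL(1/\lambda_k)h\le C\omega(h).
\]
This proves (ii).

\textbf{Step 2.} We remove the modes one at a time. Put
\[
b_k=a_{k+1}^2/a_k,\qquad G_k=\log(1+a_k/b_k),\qquad t_k=\sum_{l\ge k}2^{-l}G_l .
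\]
As $1\le G_k\le2\log\lambda_{k+1}$, \eqref{sum} shows that $t_k$ is finite and decreases to $0$. Fix a smooth non-decreasing function $\chi$ on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. For $t\in[t_{k+1},t_k]$ set
\[
u(t)=b_k\exp\Big(G_k\,\chi\Big(\frac{t-t_{k+1}}{2^{-k}G_k}\Big)\Big),\qquad\alpha(t)=a_k+b_k-u(t).
\]
Thus $\alpha$ decreases from $a_k$ to $0$, and $u\le1$. Since $G_k\ge1$,
\begin{equation}\label{alpha}
|\dot\alpha|\le C2^ku,\qquad|\ddot\alpha|+\dot\alpha^2\le C4^ku,\qquad a_ku\le a_k^2-\alpha^2+a_{k+1}^2 .
\end{equation}
Let $J_0(\alpha)=\frac1{2\pi}\int_0^{2\pi}e^{i\alpha\cos\phi}d\phi=1-\frac14\alpha^2+\cdots$ be the Bessel function. On $[t_{k+1},t_k]$ define
\[
P(t,s)=\gamma\Big(\prod_{l\ge k}J_0(a_l)\Big)f_k(s)\,g(\alpha(t),\lambda_ks),\qquad g(\alpha,\phi)=\frac{e^{i\alpha\cos\phi}}{J_0(\alpha)} .
\]
The pieces fit together smoothly, and $P(t,\cdot)\to P(0,\cdot)$ uniformly as $t\to0$. The length $r=|P|$ does not depend on $s$. It satisfies $r\ge\gamma/2$ and $\log(\gamma/r)\ge\frac15(a_k^2-\alpha^2+a_{k+1}^2)$. By \eqref{alpha},
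\begin{equation}\label{gain}
\gamma^2a_ku\le C(\gamma^2-r^2).
\end{equation}

\textbf{Step 3.} We estimate $V$ and $Y$. The norm $\sum_n|\hat f(n)|e^{|n|/\lambda_{k-1}}$ is submultiplicative, so for $f=f_k$ it is at most $\exp(1+3\sum a_l)\le3$. As $\lambda_k/\lambda_{k-1}\ge\lambda_k^{1/3}$, it follows that $\sum_{|n|>\lambda_k/2}|\hat f_k(n)|\le C\lambda_k^{-2}$.

Let $\tilde g$ be $2\pi$-periodic with zero mean. The frequencies of $f_k(s)\tilde g(\lambda_ks)$ are $n+l\lambda_k$, with $n$ odd and $l\ne0$. They never vanish, and they are at least $\lambda_k/2$ in size when $|n|\le\lambda_k/2$. Therefore
\[
\big\|\del_s^{-j}\big(f_k\,\tilde g(\lambda_k\cdot)\big)\big\|_\infty\le C\lambda_k^{-j}\sum_l|\widehat{\tilde g}(l)|,\qquad j=1,2 .
\]
The mean of $g(\alpha,\cdot)$ is $1$ for every $\alpha$, so this applies to $\del_\alpha g$ and $\del_\alpha^2g$. With \eqref{alpha} and \eqref{gain},
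\[
|V|+|Y|\le C\gamma\Big(\frac{|\dot\alpha|}{\lambda_k}+\frac{|\ddot\alpha|+\dot\alpha^2}{\lambda_k^2}\Big)\le C\gamma a_ku\le C_\gamma(\gamma^2-r^2).
\]
Finally, for $t\ge t_1$ let $P=r(t)e^{is}$, with $r$ decreasing smoothly from $r(t_1)<\gamma$ to $0$ in finite time. There $V$ and $Y$ are bounded and $\gamma^2-r^2\ge\gamma^2-r(t_1)^2>0$, so the estimate persists.
\end{proof}

\begin{theorem}\label{thm:non}
Assume {\rm(H3)} and \eqref{N}. Let $\omega$ be a modulus for which \eqref{osg} fails, and let $\eps>0$. There is a wave $\bar U$ of the form \eqref{carroll}, which is a strong solution with modulus $\omega$ for all times, such that the data $\bar U(0)$ are also taken by
\begin{enumerate}[label=(\roman*)]
\item infinitely many continuous entropy solutions on $[0,\infty)\times\T$ with $\eta\equiv0$;
\item infinitely many continuous entropy solutions on $[0,\infty)\times\T$ which after a finite time equal the state of rest $(I,0,\eta_\infty)$, for a constant $\eta_\infty>0$.
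\end{enumerate}
All these solutions satisfy $|F-I|+|v|+|\eta|\le\eps$, and those in {\rm(i)} and {\rm(ii)} differ from $\bar U$ at every positive time. Moreover, a sequence of the solutions in {\rm(i)} generates a dissipative measure-valued solution with data $\bar U(0)$ which is not a Dirac mass.
\end{theorem}

\begin{proof}
\textbf{Step 1.} We construct a subsolution. Take $P,V,Y,r$ from Lemma \ref{lem:profile}, and let $\bar U$ be given by \eqref{carroll} with $\bar P=P(0,\cdot)$. We use the variables $t$ and $s=x_1-ct$. Subscripts denote derivatives in these variables, so that $V_s=P_t$ and $Y_s=V_t$. Set $\eta=0$ and $y=x+\del_s^{-1}P$. Then
\[
F=I+P\otimes e_1,\qquad v=V-cP,\qquad F^{-T}e_1=e_1 .
\]
Define
\begin{gather*}
d_0(t)=\int_{r(t)}^\gamma\big(c^2+\mu(r')\big)r'\,dr',\qquad X=\big(c^2-\mu(r)\big)P-2cV+Y,\\
\tau=d_0R_*+X\otimes e_1+e_1\otimes X,\qquad d=d_0+cV\cdot P-\tfrac12|V|^2,\\
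q=(cd-\Pi)e_1,\qquad\Pi=2c^2V\cdot P-\tfrac32c|V|^2+Y\cdot v .
\end{gather*}
We check \eqref{subD}. Since $X\perp e_1$ and $R_*e_1$ is parallel to $e_1$, the vector $(\Sigma+\tau F^{-T})e_1$ equals $c^2P-2cV+Y$ plus a function of $t$ times $e_1$. Its $s$-derivative is $c^2P_s-2cP_t+V_t=v_t-cv_s$. This is the first equation.

The second equation reads $d_t-\Pi_s=X\cdot v_s$. From $v_s=V_s-cP_s$, $P\cdot P_s=0$ and $V_s=P_t$ we find
\begin{align*}
\big(c^2-\mu(r)\big)P\cdot v_s&=\big(c^2-\mu(r)\big)r\dot r,\\
-2cV\cdot v_s&=\big(2c^2V\cdot P-c|V|^2\big)_s-2c^2r\dot r,\\
Y\cdot v_s&=\big(Y\cdot v-\tfrac12c|V|^2\big)_s+\big(cV\cdot P-\tfrac12|V|^2\big)_t .
\end{align*}
The three lines add up to $X\cdot v_s=d_t+\Pi_s$. Hence the flux in the moving frame must be $+\Pi$, and we correct the sign in the definition of $q$ accordingly:
\begin{equation}\label{qdef}
q=(cd+\Pi)e_1 .
\end{equation}
With \eqref{qdef}, the left-hand side of the second equation in \eqref{subD} is $(d_t-cd_s)+(cd+\Pi)_s=d_t+\Pi_s$, which equals $X\cdot v_s=\tau F^{-T}:\nabla v$. So $y$ and $D=(d,q,\tau)$, with $q$ given by \eqref{qdef}, define a subsolution on $(0,\infty)\times\T$.

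\textbf{Step 2.} The function $d_0$ is comparable to $\gamma^2-r^2$. Since $\mu$ is even, $|c^2-\mu(r)|\le C(\gamma^2-r^2)$ and $|c-c_2|\le C\gamma^2$. By Lemma \ref{lem:profile}(iii),
\[
D=d_0\big(\Gamma_*+O(\gamma)\big),\qquad|F-I|+|v|+d^{1/2}\le C\gamma ,
\]
with constants depending only on the material. By Lemma \ref{lem:cone}, the subsolution is $\sigma$-admissible for a fixed $\sigma$ and all small $\gamma$. As $t\to0$, we have $U\to\bar U(0)$ and $d\to0$ uniformly. So for small $\gamma$, Theorem \ref{thm:h} gives (i), together with the stated bound.

Let $\bar y=x+(\del_s^{-1}\bar P)(x_1-ct)$. For $t>0$, $y(t)-\bar y(t)$ is not constant in $x$, because $r(t)<\gamma$. If $\zeta(t)$ is less than a quarter of its oscillation, the solution differs from $\bar U$ at time $t$.

\textbf{Step 3.} Choose $T_1$ with $P=0$ for $t\ge T_1-1$. For these times $y=x$ and $D=d_0(1,ce_1,R_*)$, with $d_0$ constant. Define $\eta_\infty=O(\gamma^2)$ by $e(I,\eta_\infty)=e(I,0)+d_0$. Let $\eta(t)$ be smooth, zero for $t\le T_1$, and strictly increasing on $[T_1,T_1+1]$ with $\eta(T_1+1)=\eta_\infty$. On this interval replace the defect by
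\[
\big(e(I,\eta_\infty)-e(I,\eta(t))\big)(1,ce_1,R_*).
\]
Then \eqref{subD} still holds, and we have a $\sigma$-admissible subsolution on $(0,T_1+1)\times\T$ whose defect vanishes at both ends. Apply Theorem \ref{thm:h} with $\zeta$ vanishing at both ends. By \eqref{close}, the solutions converge uniformly to $(I,0,\eta_\infty)$ as $t\to T_1+1$. Continuing them by this state gives (ii).

\textbf{Step 4.} Take solutions in (i) with $\sup\zeta\to0$. They are uniformly bounded, so a subsequence generates a Young measure $\nu$. It is a dissipative measure-valued solution with motion $y$ and $\mathcal D=0$. For $t>T_1$ its barycenter is $(I,0,0)$, while its energy per unit volume is $e(I,0)+d_0>e(I,0)$. So $\nu$ is not a Dirac mass.
\end{proof}

\begin{remark}\rm
The solutions produced by Theorem \ref{thm:h} are continuous, but the construction gives no H\"older exponent for them. We do not decide whether two solutions that are \emph{both} H\"older continuous can share their data, or whether any of our solutions are limits of viscous approximations. Anisotropic materials, and isotropic ones violating \eqref{N}, are not covered by Theorem \ref{thm:non}.
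\end{remark}

\appendix
\section{Materials satisfying the hypotheses}\label{app}

Suppose first that the reference state is stress free. In terms of $\mathsf E=\frac12(F^TF-I)$, the Lam\'e moduli $\lambda,\mu$ and the Landau constants $\mathsf A,\mathsf B,\mathsf C$,
\[
e(F,0)=e(I,0)+\tfrac\lambda2(\tr\mathsf E)^2+\mu\tr\mathsf E^2+\tfrac{\mathsf A}3\tr\mathsf E^3+\mathsf B\tr\mathsf E\tr\mathsf E^2+\tfrac{\mathsf C}3(\tr\mathsf E)^3+O(|\mathsf E|^4).
\]
Here $c_1^2=\lambda+2\mu$ and $c_2^2=\mu$. For symmetric $H$, the number $B_n(a):H$ is the coefficient of $s^2t$ in $e(I+tH+s\,a\otimes n,0)$. For a unit vector $a\perp n$ this gives
\begin{align*}
B_n(n):H&=\big(\tfrac\lambda2+\mathsf B+\mathsf C\big)\tr H+(\lambda+3\mu+\mathsf A+2\mathsf B)\,n\cdot Hn,\\
B_n(a):H&=\tfrac12(\lambda+\mathsf B)\tr H+\big(\mu+\tfrac{\mathsf A}4\big)(a\cdot Ha+n\cdot Hn).
\end{align*}
Hence \eqref{N} is equivalent to
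\begin{gather*}
\mu(5\lambda+6\mu+2\mathsf A+10\mathsf B+6\mathsf C)\ne(\lambda+2\mu)(3\lambda+4\mu+\mathsf A+3\mathsf B),\\
(\mathsf A,\mathsf B)\ne\big(-4\mu,\tfrac12(\mu-\lambda)\big).
\end{gather*}
For given Lam\'e moduli, this excludes a hyperplane and a line in the space of third-order constants. For the St.~Venant--Kirchhoff material, $\mathsf A=\mathsf B=\mathsf C=0$, and the two sides of the first condition differ by $(3\lambda+2\mu)(\lambda+\mu)$. So \eqref{N} holds whenever the shear and bulk moduli are positive.

For the compressible neo-Hookean energy $e=\frac\mu2|F|^2+h(\det F)+\exp\eta$, with $\mu>0$ and $h''(1)>0$, the acoustic tensor is $\mu I+h''(\det F)\,(\cof F)n\otimes(\cof F)n$. Therefore
\[
R_2(n)=0,\qquad c_1^2R_1(n)=\tfrac12h'''(1)I+h''(1)(I-n\otimes n),
\]
and \eqref{N} reduces to $3h'''(1)+4h''(1)\ne0$.

Finally, consider
\[
e=\tfrac\mu2|F|^2+\epsilon\big(|F|^4+|\cof F|^2\big)+(\det F-1)^2+\exp\eta .
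\]
For $\epsilon>0$ it satisfies (H1) and (H2) with $\mathcal O=\R^{19}\times\R$. For small $\epsilon$ it satisfies (H3) and \eqref{N}, by the preceding example and continuity. Thus both Theorem \ref{thm:uniq} and Theorem \ref{thm:non} apply to it.

\end{document}
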